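# Decimation duality between β and 4/β for every rational β

Claude

*Autonomous unpublished manuscript*

**Abstract.** Forrester proved that every $q$-th point of a classical ensemble with $\beta=2/q$ forms a classical ensemble with $\beta=2q$. We extend this to all rational $\beta$: every $q$-th point at $\beta=2p/q$ has the same joint law as every $p$-th point at $\beta=2q/p$. This holds for the Jacobi, Laguerre, Gaussian and circular ensembles, and for their bulk and edge limits. For Jacobi ensembles we classify all such identities that retain at least three points. The classification contains a new family of identities with shifted starting indices, which also gives an exact one-point duality at irrational $\beta$.

## 1. Introduction

Write $X\sim \mathrm{ME}_{\beta,n}(w)$ if $X_1<\dots<X_n$ has density proportional to $\prod_i w(x_i)\prod_{i<l}|x_i-x_l|^\beta$. The Jacobi, Laguerre and Gaussian weights are supported on $(0,1)$, $(0,\infty)$ and $\mathbb R$. Write $X\sim\mathrm{CE}_{\beta,n}(u,\tau)$ if $0<X_1<\dots<X_n<2\pi$ has density proportional to
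$$\prod_l |1-e^{\mathrm i x_l}|^{u}e^{\tau x_l}\prod_{l<m}|e^{\mathrm i x_l}-e^{\mathrm i x_m}|^\beta .$$

### Previous results

Mehta and Dyson [MD] showed that alternate points of the circular ensemble with $\beta=1$ form the circular ensemble with $\beta=4$. Forrester and Rains [FR] proved the analogues on the line. Forrester [F1] then proved that for every integer $q\ge2$, if $X\sim\mathrm{ME}_{2/q,\,q(N+1)-1}(x^u(1-x)^v)$, then
$$(X_q,X_{2q},\dots,X_{Nq})\sim \mathrm{ME}_{2q,N}\big(x^{q(u+2)-2}(1-x)^{q(v+2)-2}\big).$$
He also proved a variant starting at $X_1$ when $u=0$, and Laguerre, Gaussian and circular versions. All of them follow from his generalization of the Dixon–Anderson integral.

To my knowledge this is still the strongest result of its kind. It is the form used in the recent paper [B]; see [F3] for a survey of ensemble inter-relations. For general $\beta$, the conjectured large-gap asymptotics have a $\beta\leftrightarrow4/\beta$ symmetry [FW, F2]. I know of no earlier exact identity behind it when neither $\beta/2$ nor $2/\beta$ is an integer.

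### New results

The idea is to decimate both ensembles. Fix positive integers $p,q$. Let $j,k$ be positive integers and let $u,\tilde u>-1$. Call $(j,u;k,\tilde u)$ a **matched edge** if one of the following holds:

- **(R)** $jp=kq$ and $q(u+2)=p(\tilde u+2)$;
- **(E)** $u=k-1-(j-1)p/q$ and $\tilde u=j-1-(k-1)q/p$.

**Theorem 1 (Jacobi ensembles).** Let $N,p,q,j,j',k,k'$ be positive integers, let $\beta,\tilde\beta>0$, and let $u,v,\tilde u,\tilde v>-1$. Let
$$X\sim \mathrm{ME}_{\beta,\;j+(N-1)q+j'-1}\big(x^u(1-x)^v\big),\qquad Y\sim \mathrm{ME}_{\tilde\beta,\;k+(N-1)p+k'-1}\big(x^{\tilde u}(1-x)^{\tilde v}\big).$$

(a) Suppose that $\beta=2p/q$, $\tilde\beta=2q/p$, and that $(j,u;k,\tilde u)$ and $(j',v;k',\tilde v)$ are matched edges. Then
$$(X_{j+iq})_{0\le i<N}\overset{d}{=}(Y_{k+ip})_{0\le i<N}.\tag{1}$$

(b) Conversely, suppose that $N\ge3$ and (1) holds. Then either the hypotheses of (a) hold, or the identity is trivial, meaning $(\beta,q,j,j',u,v)=(\tilde\beta,p,k,k',\tilde u,\tilde v)$.

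Let $\mathrm{Dec}_q$ be the following random operation on a point configuration: label the points consecutively and keep one uniformly chosen residue class of labels modulo $q$.

**Theorem 2 (other ensembles).** Let $\beta=2p/q$, $\tilde\beta=2q/p$ and $N\ge1$.

(a) For every matched edge $(j,u;k,\tilde u)$, identity (1) holds for
$$X\sim\mathrm{ME}_{\beta,\,j+Nq-1}(x^ue^{-px}),\qquad Y\sim\mathrm{ME}_{\tilde\beta,\,k+Np-1}(x^{\tilde u}e^{-qx}).$$

(b) Identity (1) holds with $(j,k)=(q,p)$ for
$$X\sim\mathrm{ME}_{\beta,\,q(N+1)-1}(e^{-px^2}),\qquad Y\sim\mathrm{ME}_{\tilde\beta,\,p(N+1)-1}(e^{-qx^2}).$$

(c) If $u,\tilde u>-1$, $q(u+2)=p(\tilde u+2)$ and $\tau\in\mathbb R$, then (1) holds with $(j,k)=(q,p)$ for
$$X\sim\mathrm{CE}_{\beta,\,q(N+1)-1}(u,p\tau),\qquad Y\sim\mathrm{CE}_{\tilde\beta,\,p(N+1)-1}(\tilde u,q\tau).$$

(d) $\mathrm{Dec}_q\,\mathrm{CE}_{\beta,qN}(0,0)\overset d=\mathrm{Dec}_p\,\mathrm{CE}_{\tilde\beta,pN}(0,0)$.

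Forrester's identities all have $p=1$. The case $(p,q)=(3,2)$, for example, says that every second point at $\beta=3$ has the law of every third point at $\beta=4/3$.

Condition (E) gives identities not stated in [F1] even for $p=1$. For instance, the points numbered $2,5,8,\dots$ of $\mathrm{ME}_{2/3,\,3N+1}(x^{-1/3}e^{-x})$ form $\mathrm{ME}_{6,N}(xe^{-3x})$.

To state the limiting forms we use three published convergence theorems, all in law as $n\to\infty$.

- The angles of $\mathrm{CE}_{\beta,n}(0,0)$, taken in $(-\pi,\pi]$ and multiplied by $n/2\pi$, converge to the simple point process $\mathrm{Sine}_\beta$ of unit intensity [KS].
- If $\lambda_{(i)}$ is the $i$-th largest point of $\mathrm{ME}_{\beta,n}(e^{-\beta x^2/4})$, then the variables $n^{1/6}(2\sqrt n-\lambda_{(i)})$ converge jointly to the stochastic Airy eigenvalues $\mathcal A^\beta_i$, $i\ge1$ [RRV].
- If $\lambda\sim\mathrm{ME}_{\beta,n}(x^ue^{-\beta x/2})$ with $u>-1$, then the variables $n\lambda_i$ converge jointly to the hard-edge points $\mathcal B^{\beta,u}_i$, $i\ge1$ [RR].

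**Corollary 3.**

(a) Let $\beta=2p/q$ and let $(j,u;k,\tilde u)$ be any matched edge. Then
$$q^{-1}\mathrm{Dec}_q\,\mathrm{Sine}_\beta\overset d=p^{-1}\mathrm{Dec}_p\,\mathrm{Sine}_{4/\beta},$$
$$\big(q^{-2/3}\mathcal A^\beta_{iq}\big)_{i\ge1}\overset d=\big(p^{-2/3}\mathcal A^{4/\beta}_{ip}\big)_{i\ge1},\qquad \big(q^{-2}\mathcal B^{\beta,u}_{j+iq}\big)_{i\ge0}\overset d=\big(p^{-2}\mathcal B^{4/\beta,\tilde u}_{k+ip}\big)_{i\ge0}.$$

(b) Let $\beta>0$ be any real number. Define $u,\tilde u$ from $(j,k)$ and $v,\tilde v$ from $(j',k')$ by (E), with $\beta/2$ in place of $p/q$. Suppose all four exceed $-1$. Then the $j$-th point of $\mathrm{ME}_{\beta,\,j+j'-1}(x^u(1-x)^v)$ has the same law as the $k$-th point of $\mathrm{ME}_{4/\beta,\,k+k'-1}(x^{\tilde u}(1-x)^{\tilde v})$.

### Method and credit

We replace Forrester's integral evaluation by a transformation between integrals of different dimensions (Theorems 4 and 5). The proof merges two fixed points at a time. A cancellation at a root of unity shows that the expansion in their distance is a single power times a convergent power series. Virasoro identities then show that the series is the same on both sides.

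The cancellation is a form of [F1, Lemma 1]. Moving one contour at a time goes back to Dotsenko and Fateev [DF], and the circular contours are those of Felder [Fe]. That Virasoro symmetry determines such expansions is the idea of Belavin, Polyakov and Zamolodchikov [BPZ]; see [MMS] for Coulomb integrals viewed as conformal blocks. The only fact we import from this literature is the commutation relation (9) below.

## 2. The integral identities

In Sections 2–5, $p$ and $q$ are coprime. Put
$$\theta=p/q,\qquad b=\sqrt\theta,\qquad \rho=b-1/b,\qquad h(c)=c(c-\rho).$$
Note that $h(b)=1$. A tilde denotes the same object with $p$ and $q$ exchanged, so $\tilde b=1/b$ and $\tilde\rho=-\rho$. Since $qb=p\tilde b$, we have
$$\tilde h(c-\rho)=\tilde h(-c)=h(c),\qquad (p-1)\tilde b=(q-1)b+\rho .\tag{2}$$

A *configuration* is a finite set of points $z$, each with a charge $c_z$. Its weight is the product over unordered pairs
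$$W=\prod_{\{z,z'\}}|z-z'|^{2c_zc_{z'}}.$$
Take *fixed* points $a_0<\dots<a_n$ with charges $\alpha_0,\dots,\alpha_n$. Put $m_l$ ordered *mobile* points of charge $b$ in the gap $(a_{l-1},a_l)$. Define
$$Z(a)=\int W\,dx,$$
where the integral is over the mobile points. Define $\tilde Z(a)$ in the same way from $\tilde b,\tilde\alpha_l,\tilde m_l$.

The integral converges when $\operatorname{Re}2b\alpha_l>-1$ for all $l$. It is jointly holomorphic in these $\alpha_l$ and in $a$ near any real configuration. Indeed, after parametrizing each gap affinely, every distance is a nonnegative combination of the gap lengths. A small complex change of $a$ therefore multiplies it by a factor uniformly close to $1$.

The function $Z$ is translation invariant. If $c_{\rm tot}$ is the total charge, then $Z$ is homogeneous of degree
$$c_{\rm tot}^2-\sum_z c_z^2+\sum_l m_l=h(c_{\rm tot})-\sum_l h(\alpha_l).\tag{3}$$

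The *standard data* are
$$m_l=q-1,\qquad \tilde m_l=p-1,\qquad \tilde\alpha_l=\alpha_l-\rho .$$
An *exceptional left end* replaces the conditions on $m_1,\tilde m_1,\alpha_0,\tilde\alpha_0$ by
$$m_1=j-1,\qquad \tilde m_1=k-1,\qquad \alpha_0=-\tilde\alpha_0=\tfrac12\big((k-1)\tilde b-(j-1)b\big),$$
for some $1\le j\le q$ and $1\le k\le p$. An *exceptional right end* is the same change to $m_n,\tilde m_n,\alpha_n,\tilde\alpha_n$, with its own pair $(j',k')$.

**Theorem 4.** Let $n\ge1$. Take standard data, possibly with one exceptional end or, if $n\ge2$, with two. Suppose the charges are real, with $2b\alpha_l>-1$ and $2\tilde b\tilde\alpha_l>-1$ for all $l$. Then $Z(a)/\tilde Z(a)$ does not depend on $a$.

If $\alpha_1,\dots,\alpha_{n-1}>\max(0,\rho)$, the ratio is $\prod_{l=1}^nS_l/\tilde S_l$. Here $S_l$ is the Selberg integral
$$S_l=\int_{0<x_1<\dots<x_{m_l}<1}\prod_s x_s^{2b\gamma_{l-1}}(1-x_s)^{2b\alpha_l}\prod_{r<s}(x_s-x_r)^{2\theta}\,dx,$$
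and $\gamma_l=\alpha_0+\sum_{s=1}^l(m_sb+\alpha_s)$.

For the circular version, take $0=\phi_1<\dots<\phi_n<2\pi$. Put charge $\alpha_l$ at $e^{\mathrm i\phi_l}$, and put $q-1$ ordered mobile points of charge $b$ on each of the $n$ arcs. With $\arg z\in[0,2\pi)$, define
$$T(\phi;\tau)=\int W\exp\Big(\tau\sum_z c_z\arg z\Big)\,d\psi ,$$
where the sum is over all points and the integral is over the mobile angles.

**Theorem 5.** Let $\tilde\alpha_l=\alpha_l-\rho$, with $2b\alpha_l>-1$ and $2\tilde b\tilde\alpha_l>-1$. For every real $\tau$, the ratio $T(\phi;\tau)/\tilde T(\phi;\tau)$ does not depend on $\phi$.

When $p=1$, there are no integrations in $\tilde Z$ or $\tilde T$. Standard data and $\tau=0$ then give the product formulas of [F1, Theorem 1].

## 3. Moving one gap onto a circle

Consider a configuration made of *radial* points $y\in[0,1)$ and *boundary* points $\zeta$ on the unit circle. Assume that $0$ and $1$ are among the fixed points, and that all charges are real with $2bc_z>-1$. Let $R$ and $C$ be the total radial and boundary charges. Using principal powers, set
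$$\Omega=W(\text{radial})\,W(\text{boundary})\prod_{y,\zeta}(1-y/\zeta)^{2c_yc_\zeta}\prod_\zeta e^{\mathrm i c_\zeta(2R+C-c_\zeta)\arg\zeta}.$$

The fixed points cut $(0,1)$ into intervals and the circle into arcs. The *last interval* is the one ending at $1$. The *last arc* is the one ending at angle $2\pi$. We assume the following.

1. Every arc other than the last carries $q-1$ mobile points.
2. There is at most one other interval, $(0,\varepsilon)$. If present, it carries $m$ mobile points, where $m=q-1$ or $2bc_0+m\theta\in\mathbb Z$. Here $c_0$ is the charge at $0$.
3. The last interval and the last arc together carry $M\le q-1$ mobile points.

Let $\gamma$ and $C_0$ be the total radial and boundary charges, not counting these last $M$ points.

Let $G$ be a symmetric function of all the mobile points $z_s$. Assume that $G\prod_s z_s^d$ is holomorphic near the closed unit polydisc, for some integer $d\ge0$ with $2bc_0-d>-1$. Define
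$$J_l=\int\Omega\,G\prod_{\zeta\text{ mobile}}\zeta\;\,dy\,d\psi ,$$
with $l$ mobile points on the last arc and $M-l$ in the last interval. The integral is over the ordered mobile radii and angles, and it converges absolutely.

**Lemma 6.** We have $J_M=\kappa(\gamma)J_0$, where
$$\kappa(\gamma)=e^{\mathrm i\pi\left(Mb(2\gamma+C_0)+M(M-1)\theta\right)}\prod_{s=0}^{M-1}2\sin\pi(2b\gamma+s\theta).$$

*Proof.* We may assume $M\ge1$, so that $q\ge2$. Put
$$[r+1]=\sum_{s=0}^re^{\mathrm i\pi\theta(r-2s)}.$$
Since $e^{2\pi\mathrm i\theta}$ is a primitive $q$-th root of unity, $[q]=0$ and $[r]\ne0$ for $1\le r<q$.

Fix $0\le l<M$. Let $\mathcal X$ be a configuration with one mobile point missing: it has $l$ mobile points on the last arc and $M-l-1$ in the last interval. Let $R,C$ be its total charges. On the unit disc slit along $[0,1)$, consider the holomorphic function
$$F(z)=\Omega(\mathcal X)\,G(\mathcal X+z)\prod_y(y-z)^{2bc_y}\prod_\zeta e^{2\mathrm ibc_\zeta\arg\zeta}(1-z/\zeta)^{2bc_\zeta}.$$
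Here $\mathcal X+z$ is $\mathcal X$ with a mobile point added at $z$.

Let $R(x)$ be the charge of $\mathcal X$ in $[0,x)$. Let $C(\psi)$ be its boundary charge at angles in $[0,\psi)$. The boundary values of $F$ are
$$F(x\pm\mathrm i0)=e^{\mp2\pi\mathrm ibR(x)}\,(\Omega G)(\mathcal X+x),$$
$$F(e^{\mathrm i\psi})=e^{\mathrm i\pi b(C-2C(\psi)-2R)}\,(\Omega G)(\mathcal X+e^{\mathrm i\psi}).$$
For the second formula, write $y-z=(-z)(1-y/z)$ with $\arg(-z)=\psi-\pi$. Also use that the principal argument of $1-e^{\mathrm i\eta}$ is $(\eta-\pi\operatorname{sgn}\eta)/2$ for $0<|\eta|<2\pi$.

All singularities of $F$ have exponent greater than $-1$. Cauchy's theorem therefore gives
$$2\int_0^1\sin(2\pi bR(x))\,(\Omega G)(\mathcal X+x)\,dx=\int_0^{2\pi}e^{\mathrm i\pi b(C-2C(\psi)-2R)}(\Omega G)(\mathcal X+e^{\mathrm i\psi})\,e^{\mathrm i\psi}d\psi.\tag{4}$$

Integrate (4) over $\mathcal X$. If an interval or arc holds $r$ mobile points of $\mathcal X$, the added point can occupy $r+1$ positions in their order. By symmetry, each position gives the same integral, with a different sine or phase in front. We sum these coefficients.

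- For an interval with total charge $R_0$ at or to the left of its left endpoint, the sum is
$$2\sum_{s=0}^r\sin\pi(2bR_0+2s\theta)=2[r+1]\sin\pi(2bR_0+r\theta).$$
By assumption 2, this vanishes for $(0,\varepsilon)$.
- For an arc, the sum is $[r+1]$ times a phase. By assumption 1, this vanishes except on the last arc.

What remains is
$$2[M-l]\sin\pi\big(2b\gamma+(M-l-1)\theta\big)\,J_l=e^{-\mathrm i\pi b(2R+C_0)}[l+1]\,J_{l+1},$$
where $R=\gamma+(M-l-1)b$. Iterate for $l=0,\dots,M-1$. The nonzero factors $[1],\dots,[M]$ cancel, and the lemma follows. ∎

## 4. Merging two fixed points

Let $n\ge2$ and $a_0=0$. Put
$$h_l=h(\alpha_l),\qquad \gamma=\alpha_0+m_1b+\alpha_1,\qquad \delta=h(\gamma)-h_0-h_1.$$
Call the points in $[0,a_1]$ *inner* and the others *outer*. Let $Z'(a_2,\dots,a_n)$ be the integral obtained by replacing all the inner points by one fixed charge $\gamma$ at $0$. Define
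$$\mathcal D_r=\sum_{l=2}^n\Big((r-1)h_la_l^{-r}-a_l^{1-r}\partial_{a_l}\Big).$$
For a partition $\mu=(\mu_1,\dots,\mu_s)$, write $\mathcal D_\mu=\mathcal D_{\mu_1}\cdots\mathcal D_{\mu_s}$.

**Proposition 7.** Suppose that $m_2\le q-1$, and that $m_1=q-1$ or $2b\alpha_0+m_1\theta\in\mathbb Z$. Suppose that $2b\gamma$ and all $2b\alpha_l$ exceed $-1$. If $\gamma$ lies outside a countable set depending only on $b$, then for $0<a_1<\dots<a_n$,
$$Z(a)=S_1\sum_{d\ge0}a_1^{\delta+d}\sum_{|\mu|=d}B_\mu\,\mathcal D_\mu Z'.\tag{5}$$
The coefficient $B_\mu$ depends only on $\mu$ and on $(\rho^2,h_0,h_1,h(\gamma))$.

*Proof.* Let $\Lambda=\mathbb C[t_1,t_2,\dots]$, graded by $\deg t_r=r$, and let $\Lambda_d$ be its part of degree $d$. Put
$$P_r=\sum_{z\text{ inner}}c_zz^r,\qquad Q_r=\sum_{w\text{ outer}}c_ww^{-r},\qquad E=\exp\Big(-2\sum_{r\ge1}P_rt_r/r\Big),$$
with $P_0=\gamma$. By scaling and (3), there are $\Psi_d\in\Lambda_d$, with $\Psi_0=S_1$, such that
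$$\int W(\text{inner})\,E\,dx=\sum_{d\ge0}a_1^{\delta+d}\,\Psi_d\tag{6}$$
as formal series in $t$.

Let $W'$ be the integrand of $Z'$. For $f\in\Lambda$ and $2b\gamma>\deg f-1$, define
$$\Phi_\gamma(f)=\int W'f(Q_1,Q_2,\dots)\,dx.$$
This is a function of $a_2,\dots,a_n$, and $\Phi_\gamma(1)=Z'$. In $\Phi_\gamma$ we treat $\gamma$ as a free parameter.

**Step 1: a convergent expansion.** Normalize $a_2=1$, and temporarily freeze the points $w>1$. Apply Lemma 6 to $\Phi_\gamma(f)$ with $M=m_2$, $C_0=\alpha_2$ and no extra interval. Take $G$ to be $f(Q)$ times the product of the factors $(w-z)^{2bc_w}$ between the frozen points and the mobile points $z$ in the disc. After integrating over the frozen mobile points, we get
$$\Phi_\gamma(f)=\kappa(\gamma)^{-1}\int f(Q)\,d\omega_\gamma .\tag{7}$$

Here $\omega_\gamma$ is a finite complex measure on outer configurations whose first $m_2$ mobile points lie on the unit circle. Its density is
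$$\Omega(\{0\}\cup\text{boundary})\;W(\{w>1\})\prod_{w>1}\Big(w^{2\gamma c_w}\prod_\zeta(w-\zeta)^{2c_wc_\zeta}\Big)\prod_{\zeta\text{ mobile}}\zeta ,$$
where the origin has charge $\gamma$.

All outer points now have modulus at least $1$. Hence the integral in (7) is entire in $\gamma$. It is jointly holomorphic in $\gamma$ and $a_3,\dots,a_n$, by the argument of Section 2 and the bound $|w-\zeta|\ge w-1$. Together with homogeneity in $(a_2,\dots,a_n)$, formula (7) thus continues $\Phi_\gamma(f)$ and its $a$-derivatives analytically to all $\gamma$ with $\kappa(\gamma)\ne0$. From now on $\Phi_\gamma$ denotes this continuation.

Next apply Lemma 6 to $Z$ itself, with extra interval $(0,a_1)$. Assumption 2 holds by hypothesis. The constant $\kappa(\gamma)$ is the same as before, and we obtain
$$Z=\kappa(\gamma)^{-1}\iint W(\text{inner})\prod_{z\text{ inner}}\ \prod_{w\text{ outer}}(1-z/w)^{2c_zc_w}\,dx\,d\omega_\gamma .$$
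The double product equals $\exp(-2\sum_rP_rQ_r/r)$. Its expansion by degree converges uniformly, because $|z/w|\le a_1<1$. So (6) and (7) give
$$Z=\sum_{d\ge0}a_1^{\delta+d}\,\Phi_\gamma(\Psi_d).\tag{8}$$
By homogeneity, (8) holds for every $a_2$.

**Step 2: Virasoro operators.** On $\Lambda$, define $A_0=\gamma$ and, for $r\ge1$, define $A_r=-\frac r2\partial_{t_r}$ and $A_{-r}=-t_r$. Then $[A_r,A_s]=\frac r2\mathbf 1_{r+s=0}$. Put
$$L_r=\sum_{s\in\mathbb Z}A_sA_{r-s}-\rho(r+1)A_r\quad(r\ne0),\qquad L_0=h(\gamma)+\deg .$$
This is the standard oscillator representation of the Virasoro algebra [KR, Lectures 2–3], so
$$[L_r,L_s]=(r-s)L_{r+s}+\frac{1-6\rho^2}{12}(r^3-r)\mathbf 1_{r+s=0}.\tag{9}$$
We claim that for $r\ge1$,
$$L_r\Psi_d=\big(\delta+d-r+(r+1)h_1\big)\Psi_{d-r},\tag{10}$$
$$\Phi_\gamma(L_{-r}f)=\mathcal D_r\Phi_\gamma(f),\tag{11}$$
where $\Psi_d=0$ for $d<0$.

Both identities are analytic in the charges of the fixed points. For (11), continue first in $\alpha_2,\dots,\alpha_n$ with $\gamma$ large, and then in $\gamma$ using Step 1. It therefore suffices to prove them when all these charges are large and positive.

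In that case the integrals are over real domains. The integrands vanish on the boundary and have integrable first derivatives, since $\theta>0$. Total derivatives in mobile points integrate to zero, and derivatives in fixed points commute with integration.

*Proof of (10).* Symmetrizing over pairs of inner points gives
$$\sum_zz^{r+1}\partial_z\log W(\text{inner})=\sum_{z\ne z'}c_zc_{z'}\frac{z^{r+1}-z'^{\,r+1}}{z-z'}=\sum_{s=0}^rP_sP_{r-s}-(r+1)\sum_zc_z^2z^r .$$
We also have $\sum_zz^{r+1}\partial_z\log E=-2\sum_{s\ge1}t_sP_{r+s}$, and $A_sE=P_sE$ for $s\ge0$. Hence
$$\sum_z\big(z^{r+1}\partial_z+(r+1)h(c_z)z^r\big)\big(W(\text{inner})E\big)=W(\text{inner})\,L_rE .$$
Since $h(b)=1$, each mobile point contributes a total derivative $\partial_z(z^{r+1}\,\cdot\,)$. The point $0$ contributes nothing. So $L_r$ acts on (6) as $a_1^{r+1}\partial_{a_1}+(r+1)h_1a_1^r$, which is (10).

*Proof of (11).* In the same way, summing over outer points,
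$$-\sum_ww^{1-r}\partial_w\log W'=-2\gamma Q_r+\sum_{s=1}^{r-1}Q_sQ_{r-s}-(r-1)\sum_wc_w^2w^{-r},$$
and $-\sum_ww^{1-r}\partial_wQ_s=sQ_{r+s}$. By definition,
$$L_{-r}=-(2\gamma+(r-1)\rho)t_r+\sum_{s=1}^{r-1}t_st_{r-s}+\sum_{s\ge1}s\,t_{r+s}\partial_{t_s}.$$
Therefore
$$\sum_w\big((r-1)h(c_w)w^{-r}-w^{1-r}\partial_w\big)\big(W'f(Q)\big)=W'\,(L_{-r}f)(Q).$$
The mobile points again contribute total derivatives, and the fixed points contribute $\mathcal D_r$. Integrating gives (11).

**Step 3: the coefficients.** For a partition $\mu=(\mu_1,\dots,\mu_s)$, write $L_{-\mu}=L_{-\mu_1}\cdots L_{-\mu_s}$ and $L_\mu=L_{\mu_s}\cdots L_{\mu_1}$. Define $A_{\pm\mu}$ likewise, and let $\#\mu=s$.

For partitions $\lambda,\mu$ of $d$, let $H_{\lambda\mu}=L_\lambda L_{-\mu}1$, which is a scalar. By (9), and since $L_r1=0$ for $r>0$, it is a universal polynomial in $\rho^2$ and $h(\gamma)$.

For $r\ne0$, the operator $L_r-2\gamma A_r$ does not depend on $\gamma$. Hence
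$$(2\gamma)^{-\#\lambda-\#\mu}H_{\lambda\mu}\longrightarrow A_\lambda A_{-\mu}1\qquad(\gamma\to\infty).$$
The limit is a diagonal matrix with nonzero diagonal entries. So for each $d$, $\det H$ is a nonzero polynomial in $\gamma$. We exclude its zeros for all $d$. We also exclude all $\gamma$ with $2b\gamma\in\mathbb Z+\theta\mathbb Z$, which covers the zeros of $\kappa$.

For the remaining $\gamma$, the vectors $L_{-\mu}1$ with $|\mu|=d$ are linearly independent, so they form a basis of $\Lambda_d$. Write
$$\Psi_d=S_1\sum_{|\mu|=d}B_\mu L_{-\mu}1 .$$
Applying $L_\lambda$ gives $\sum_\mu H_{\lambda\mu}B_\mu=L_\lambda\Psi_d/\Psi_0$. By (10), the right side is a universal polynomial in $\delta$ and $h_1$. Thus $B_\mu$ depends only on $\mu$ and $(\rho^2,h_0,h_1,h(\gamma))$.

Finally, (11) gives $\Phi_\gamma(L_{-\mu}1)=\mathcal D_\mu Z'$. Substituting into (8) proves (5). ∎

## 5. Proofs of the integral identities

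**Proof of Theorem 4.** By (2), $\tilde h(\tilde\alpha_l)=h(\alpha_l)$ for every $l$. If $n=1$, we may reflect so that the right end is not exceptional. Then $\tilde\alpha_1=\alpha_1-\rho$ in all cases.

For both kinds of left end,
$$\alpha_0+m_1b=\tilde\alpha_0+\tilde m_1\tilde b .$$
For a standard end this follows from (2), and for an exceptional end it follows from the definition. The merged charges therefore satisfy
$$\tilde\gamma=\gamma-\rho,\qquad \tilde h(\tilde\gamma)=h(\gamma),\qquad\tilde\delta=\delta .\tag{12}$$

We use induction on $n$. For $n=1$, (3) and (12) give $Z=S_1(a_1-a_0)^\delta$ and $\tilde Z=\tilde S_1(a_1-a_0)^\delta$.

Let $n\ge2$, and translate so that $a_0=0$. First take $\alpha_1>\max(0,\rho)$. Then $\gamma>\alpha_0$ and $\tilde\gamma>\tilde\alpha_0$, so $Z'$ and $\tilde Z'$ converge. By (12) they satisfy the hypotheses of the theorem with $n-1$ gaps. By induction, $Z'=K\tilde Z'$ for a constant $K$.

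At an exceptional left end we have $2b\alpha_0+m_1\theta=k-1$ and $2\tilde b\tilde\alpha_0+\tilde m_1\tilde\theta=j-1$. In all cases $m_2\le q-1$ and $\tilde m_2\le p-1$. So Proposition 7 applies to both $Z$ and $\tilde Z$, for all but countably many such $\alpha_1$.

The exponent $\delta$, the coefficients $B_\mu$ and the operators $\mathcal D_\mu$ are the same in the two expansions. Therefore
$$Z=(S_1/\tilde S_1)\,K\,\tilde Z.$$
By continuity this holds for every $\alpha_1>\max(0,\rho)$. Induction also gives the stated constant.

Finally, both sides of $Z(a)\tilde Z(a')=Z(a')\tilde Z(a)$ are holomorphic in $\alpha_1$ on the half-plane where $\operatorname{Re}2b\alpha_1>-1$ and $\operatorname{Re}2\tilde b\tilde\alpha_1>-1$. So this identity holds on that whole half-plane. ∎

**Proof of Theorem 5.** We must show that
$$T(\phi;\tau)\tilde T(\phi';\tau)=T(\phi';\tau)\tilde T(\phi;\tau).\tag{13}$$
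Both sides are entire in $\tau$ and holomorphic in the charges. So we may assume that all $\alpha_l>\max(0,\rho)$, and it suffices to treat uncountably many imaginary $\tau$.

Choose a further charge $\alpha_0>\max(0,\rho)$ and a number $\sigma>0$. Apply Theorem 4 with standard data to the points $a_0=0$ and $a_l=e^{\sigma\phi_l}$. This gives $Z=K\tilde Z$, with $K$ independent of $\sigma$ and $\phi$.

Write the points in $[0,1)$ as $y$, with total charge $R$. Write the remaining points as $e^{\sigma\psi}$, with charges $c_\psi$ and total charge $C$. In these variables the integrand of $Z$, including the Jacobian, is
$$W(\{y\})\prod_{\psi<\psi'}\Big(2\sinh\frac{\sigma(\psi'-\psi)}2\Big)^{2c_\psi c_{\psi'}}\prod_{y,\psi}(1-ye^{-\sigma\psi})^{2c_yc_\psi}\prod_\psi e^{\sigma c_\psi(2R+C-c_\psi)\psi}\prod_{\psi\text{ mobile}}\sigma e^{\sigma\psi}.$$

Now let $\sigma\ne0$ range over the half-strip $\operatorname{Re}\sigma\ge0$, $|\operatorname{Im}\sigma|\le1$. Since $0<\psi'-\psi<2\pi$, none of the bases lies in $(-\infty,0]$. Their exponents are positive, so the integrand is bounded, locally uniformly in $\sigma$. Hence $Z$ is holomorphic inside the half-strip and continuous up to $\sigma=\mathrm i$. The same holds for $\tilde Z$, so $Z=K\tilde Z$ persists at $\sigma=\mathrm i$.

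At $\sigma=\mathrm i$, $Z$ equals the integral $J_0$ of Lemma 6, up to a phase independent of $\phi$. Here $G=1$, $M=q-1$, $\gamma=\alpha_0$, and there is no extra interval. Apply Lemma 6 to both sides. For all but countably many $\alpha_0$ we obtain
$$J_{q-1}=K'\tilde J_{p-1},$$
with $K'$ independent of $\phi$.

In $J_{q-1}$ the only radial point is $0$, and the total boundary charge is $C_*=\sum_{l=1}^n\alpha_l+n(q-1)b$. Put $\nu=2\alpha_0+C_*-\rho$. Then $c(2\alpha_0+C_*-c)=c\nu-h(c)$. Using $h(b)=1$, we find
$$J_{q-1}=e^{-\mathrm i\sum_{l\ge1}h(\alpha_l)\phi_l}\;T(\phi;\mathrm i\nu).$$
By (2), $\tilde C_*=C_*$ and $\tilde\nu=\nu$, and the exponential prefactors on the two sides agree. This proves (13) at $\tau=\mathrm i\nu$ for uncountably many real $\nu$. ∎

## 6. Proofs of the probabilistic statements

**Proof of Theorem 1(a).** Suppose first that $p,q$ are coprime, that $j,j'\le q$, and that $k,k'\le p$. Apply Theorem 4 with $n=N+1$, $a_0=0$, $a_n=1$, and
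$$\alpha_1=\dots=\alpha_N=b,\qquad \alpha_0=\frac u{2b},\qquad \alpha_n=\frac v{2b}.$$
The interior dual charges are $b-\rho=\tilde b$.

Under (R) we have $(j,k)=(q,p)$ and $2\tilde b(\alpha_0-\rho)=\tilde u$, which is a standard end. Condition (E) is exactly an exceptional end, with $2\tilde b\tilde\alpha_0=\tilde u$. The right end is treated in the same way.

As functions of $a_1,\dots,a_N$, the integrals $Z$ and $\tilde Z$ are then the unnormalized densities of the two sides of (1). They are proportional, so (1) holds.

In general, write $(p,q)=g(p_0,q_0)$ with $p_0,q_0$ coprime. For every matched edge there is an integer $s\ge0$ such that
$$1\le j-sq_0\le q_0,\qquad 1\le k-sp_0\le p_0 .$$
This is clear under (R). Under (E), the inequalities $u,\tilde u>-1$ say that the intervals $\big(\frac{j-1}{q_0},\frac j{q_0}\big)$ and $\big(\frac{k-1}{p_0},\frac k{p_0}\big)$ meet. They therefore lie in a common interval $(s,s+1)$.

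The edge $(j-sq_0,u;k-sp_0,\tilde u)$ is again matched. Choose $s'$ likewise at the right end. Apply the case already proved to $(p_0,q_0)$, with $s+g(N-1)+s'+1$ retained points. Then (1) is a marginal of the resulting identity. ∎

**Proof of Theorem 1(b).** In this proof put $\theta=\beta/2$ and $\tilde\theta=\tilde\beta/2$. As $\varepsilon\to0$,
$$\mathbb P(X_r<\varepsilon)\asymp\varepsilon^{\,r(u+1+(r-1)\theta)},\qquad \mathbb P\big(\tfrac13<X_j<\tfrac12,\ X_{j+q}-X_j<\varepsilon\big)\asymp\varepsilon^{\,q+\theta q(q+1)} .$$
For the upper bounds, bound by $1$ all the factors between the clustered points and the other points, and rescale the cluster. For the lower bounds, keep the other points at a fixed distance from the cluster. The analogous estimates hold for $Y$.

By (1) and the first estimate, the quadratic polynomials
$$(j+tq)\big(u+1+(j+tq-1)\theta\big)\quad\text{and}\quad(k+tp)\big(\tilde u+1+(k+tp-1)\tilde\theta\big)$$
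agree at $t=0,1,2$. Hence they are equal. Comparing leading coefficients gives $\theta q^2=\tilde\theta p^2=:\chi$. Comparing roots gives the equality of multisets
$$\Big\{\frac jq,\ \frac{j-1}q+\frac{u+1}{q\theta}\Big\}=\Big\{\frac kp,\ \frac{k-1}p+\frac{\tilde u+1}{p\tilde\theta}\Big\}.\tag{14}$$
The second estimate gives $q+\chi/q=p+\chi/p$. So either $\chi=pq$ or $p=q$.

If $\chi=pq$, then $\theta=p/q$ and $\tilde\theta=q/p$. Matching the entries of (14) in the order written gives (R). Matching them crosswise gives (E).

If $p=q$, then $\theta=\tilde\theta$. The direct matching gives $j=k$. The crosswise matching gives $k>j-1$ and $j>k-1$, so again $j=k$. Then (14) forces $u=\tilde u$.

The reflection $x\mapsto1-x$ gives the same conclusions at the right end. ∎

**Proof of Theorem 2.** For (a), use Theorem 1(a) with $(j',k')=(q,p)$, $v=pL-2$ and $\tilde v=qL-2$. Multiply all points by $L$ and let $L\to\infty$.

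For (b), take in addition $(j,k)=(q,p)$, $u=v$ and $\tilde u=\tilde v$. Rescale instead by $x\mapsto\sqrt L\,(2x-1)$. In both cases the normalized densities converge in $L^1$ by dominated convergence, so (1) passes to the limit.

For (c), apply Theorem 5 to the reduced fraction $p/q$. Take $\alpha_1=u/2b$, all other charges equal to $b$, and the parameter $\sqrt{pq}\,\tau$. Since $b\sqrt{pq}=p$ and $\tilde b\sqrt{pq}=q$, the integrals $T$ and $\tilde T$ are the unnormalized densities of the retained points. If $p,q$ are not coprime, take a further marginal.

For (d), choose a point of $\mathrm{CE}_{\beta,qN}(0,0)$ uniformly at random. It is uniform on the circle. The other angles, measured from it, are independent of it and have law $\mathrm{CE}_{\beta,qN-1}(\beta,0)$. The same holds on the dual side. Since $q(\beta+2)=p(\tilde\beta+2)$, part (c) gives the claim for $N\ge2$. For $N=1$, both sides are a single uniform point. ∎

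**Proof of Corollary 3.** (a) The randomized operation $\mathrm{Dec}_q$ is weakly continuous at simple configurations. Indeed, in any bounded interval it just keeps a uniform residue class of the points lying there. Multiply the angles in Theorem 2(d) by $N/2\pi$ and let $N\to\infty$. This gives the $\mathrm{Sine}_\beta$ identity.

In Theorem 2(b), $\lambda=\sqrt{2q}\,X$ has weight $e^{-\beta\lambda^2/4}$. The retained points are also those numbered $q,2q,\dots$ from the top. Put $L=N+1$, so that there are $qL-1$ points. Evaluated at the $iq$-th largest point of $X$, the function $L^{1/6}(2\sqrt L-\sqrt2\,x)$ converges to $q^{-2/3}\mathcal A^\beta_{iq}$, jointly in $i$. Evaluated at the $ip$-th largest point of $Y$, the same function converges to $p^{-2/3}\mathcal A^{4/\beta}_{ip}$.

In Theorem 2(a), $\lambda=qX$ has weight $\lambda^ue^{-\beta\lambda/2}$, and there are $qN+O(1)$ points. So $NX_{j+iq}$ converges to $q^{-2}\mathcal B^{\beta,u}_{j+iq}$, jointly in $i$. Likewise $NY_{k+ip}$ converges to $p^{-2}\mathcal B^{4/\beta,\tilde u}_{k+ip}$.

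(b) For rational $\beta$ this is Theorem 1(a) with $N=1$. The numbers of points do not depend on $\beta$, the four inequalities define an open set of $\beta$, and both laws are continuous in $\beta$ on that set. Approximating $\beta$ by rationals completes the proof. ∎
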